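\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\renewcommand{\theenumi}{\roman{enumi}}

\DeclareMathOperator{\Zg}{Zg}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Seq}{Seq}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\fun}{fun}
\DeclareMathOperator{\im}{im}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\overline{S}}
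\newcommand{\bl}{\bar{\ell}}

\begin{document}
\title[Definable subcategories for string and gentle algebras.]{Definable subcategories for string algebras and for homotopy categories of gentle algebras.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all closed subsets of the Ziegler spectrum, or equivalently all definable subcategories, for the modules over any string algebra and for the homotopy category of projectives over any gentle algebra. The field is arbitrary and the algebra need not be domestic. A closed set is given by a subshift of words together with, for each band in the subshift, a closed subset of the Ziegler spectrum of $k[T,T^{-1}]$. The only constraints are three conditions recording how the band is approached by other words. We deduce that every indecomposable pure-injective is elementarily equivalent to a string or band object, and we classify all objects up to elementary equivalence. The main step is to show that every definable subcategory is generated by the string and band objects which it contains.
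\end{abstract}
\maketitle

\section{Introduction.}\label{intro}

The first question which model theory asks about a class of modules is which first-order theories its members can have. For abelian groups the answer is due to Szmielew \cite{Szm}. Over any ring, a theorem of Baur \cite{Bau} reduces the question to one about positive-primitive (pp) formulas. Ziegler \cite{Zie} then turned it into topology: apart from certain multiplicities, complete theories correspond to the closed subsets of a space whose points are the indecomposable pure-injective modules. The same closed sets parametrise the definable subcategories of the module category, and the Serre subcategories of the category of coherent functors.

For tame hereditary algebras this space was described by Prest \cite{Pre98} and Ringel \cite{Rin98}. String algebras are a natural next case, since their finite-dimensional modules are given by words \cite{GP,BR}. Ringel \cite{Rin95} constructed points from eventually periodic words. For domestic string algebras Puninski and Prest \cite{PP16} proved that his list is complete, and Laking, Prest and Puninski \cite{LPP} used the list to determine the topology.

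Non-domestic string algebras, such as $k[x,y]/(xy,x^2,y^3)$, are much less well understood. Prest and Puninski \cite{PP04} classified the points attached to one-sided words. Harland \cite{Har} attached a point to every non-periodic word, and Bennett-Tennenhaus and Crawley-Boevey \cite{BC} classified the $\Sigma$-pure-injective modules. These results concern modules with a \emph{homogeneous} element, that is, an element which belongs to one definite word. A general pure-injective has no such element. Indeed, over a countable field there are non-zero pure-injectives without indecomposable summands, by work of Puninski \cite{Pun}.

A recent preprint of Sardar \cite{Sar} proposes a surface model for the closure of the string modules, for finite-dimensional algebras over algebraically closed fields. It treats the list of points as known, and its comparison map to the whole spectrum is stated to be a homeomorphism only in the domestic case \cite[Theorem C]{Sar}. We do not assume a list of points, and we use nothing from \cite{Sar}.

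Krause \cite{Kra00,Kra02} and Garkusha and Prest \cite{GaP} carried these notions over to compactly generated triangulated categories. One such category is the homotopy category $\mathcal{K}(\Lambda\text{-}\mathbf{Proj})$ for a gentle algebra $\Lambda$. Arnesen, Laking, Pauksztello and Prest \cite{ALPP} described its spectrum when $\Lambda$ is derived-discrete. For every gentle algebra, Bennett-Tennenhaus \cite{Ben} proved that the $\Sigma$-pure-injective objects are coproducts of string and band complexes, and conjectured that the classification extends to all pure-injectives.

In this article we find all the closed sets, in both settings. Let $k$ be any field and let $A=k[T,T^{-1}]$. Let $\mathcal{C}$ be one of the following categories:
\begin{itemize}
\item $\Lambda\text{-}\mathbf{Mod}$, where $\Lambda$ is a string algebra over $k$ with finite quiver, possibly infinite-dimensional like $k[x,y]/(xy)$;
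\item $\mathcal{K}(\Lambda\text{-}\mathbf{Proj})$, where $\Lambda$ is a finite-dimensional gentle algebra over $k$.
\end{itemize}
Let $\Omega$ be the set of finite and infinite words for $\mathcal{C}$ with a marked position, taken up to inversion. In the second case these are graded homotopy words. Two words are close if they agree for a long way on both sides of the mark. A \emph{subshift} is a closed subset of $\Omega$ which is stable under moving the mark. The two halves of a word are compared in the usual lexicographic order, and $u\ll w$ means that both halves of $u$ are strictly smaller than those of $w$.

Each aperiodic word $w$ has a \emph{string point} $N(w)$, a certain indecomposable summand of the direct product version of the string module or complex. The orbit of a periodic word is called a \emph{cycle}, and we fix a word $w_O$ in each cycle $O$. Each point $U$ of the Ziegler spectrum $\Zg(A)$ gives a \emph{band point} $S(w_O,U)$, the band module or complex with coefficients in $U$. Precise definitions are in \S\S\ref{secwords}--\ref{secaper} and \S\ref{secalg}.

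\begin{theorem}\label{mainA}
There is an inclusion-preserving bijection between the definable subcategories of $\mathcal{C}$, or equivalently the closed subsets of its Ziegler spectrum, and the pairs $(X,(Z_O))$ of the following kind. The set $X\subseteq\Omega$ is a subshift. For each cycle $O\subseteq X$, the set $Z_O$ is a non-empty closed subset of $\Zg(A)$, and:
\begin{itemize}
\item[(a)] if $w_O$ is not isolated in $X$, then $Z_O$ contains $k(T)$;
\item[(b)] if $w_O$ is a limit of words $u\in X$ with $u\ll w_O$, then $Z_O$ contains every Pr\"ufer module;
\item[(c)] if $w_O$ is a limit of words $u\in X$ with $u\gg w_O$, then $Z_O$ contains every adic module.
\end{itemize}
The subcategory given by such a pair is generated by the $N(w)$ with $w\in X$ aperiodic and the $S(w_O,U)$ with $U\in Z_O$. It contains no other string or band points.
\end{theorem}

\begin{theorem}\label{mainB}
The following statements hold in $\mathcal{C}$.
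\begin{enumerate}
\item Every irreducible closed subset of the Ziegler spectrum is the closure of a string or band point.
\item Every indecomposable pure-injective object is elementarily equivalent to a string or band point.
\item Every object is elementarily equivalent to a coproduct of string and band points.
\end{enumerate}
\end{theorem}

Thus the classification conjectured in \cite{Ben} holds up to elementary equivalence, for all gentle algebras and all objects, and so does its analogue for all string algebras. We do not classify pure-injectives up to isomorphism; the modules in \cite{Pun} show that (iii) fails for isomorphism, even for pure-injectives. Corollary \ref{invariants} gives an explicit basis of open sets and a complete system of elementary invariants.

The proof begins with the functorial filtrations of \cite{GP,BR,Cra18}. Although a given object may have no homogeneous elements, a \emph{minimal} word at which an implication between pp formulas fails always carries one, in some object of the same definable subcategory. This leads to Theorem \ref{density}, which says that a definable subcategory is generated by its string and band points. Periodic words are handled by a Mayer--Vietoris sequence. It shows that the splitting of linear relations, proved in \cite{Cra18,BC} under finiteness hypotheses, needs no hypothesis.

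In \S\ref{secmodel} we collect the model theory which we need. In \S\ref{secwords} we set up bunches of chains, which let us treat modules and complexes together. In \S\ref{secper} and \S\ref{secaper} we study band points and string points. In \S\ref{seclift} we prove that they generate, and in \S\ref{seclim} we find which of them lie in the closure of a given set. In \S\ref{secalg} we return to string and gentle algebras, and in \S\ref{secend} we prove Theorems \ref{mainA} and \ref{mainB}.

\section{Definable subcategories and the Ziegler spectrum.}\label{secmodel}

We work with many-sorted modules, that is, with modules over a ring with several objects. General references are \cite{Zie,PSL} and, for the many-sorted case, \cite{Pre11}.

\begin{notation}
For pp formulas $\varphi,\psi$ in the same free variables, the \emph{pair} $\varphi/\psi$ is the functor $M\mapsto\varphi(M)/(\varphi(M)\cap\psi(M))$. A \emph{definable subcategory} $\D$ is the class of objects on which some set of pairs vanishes. Its indecomposable pure-injectives are its \emph{points}, and they form the space $\Zg(\D)$. The sets $(F)=\{N\mid F(N)\neq0\}$, for pairs $F$, are a basis of open sets. We write $\fun(\D)$ for the abelian category of pairs modulo those which vanish on $\D$.
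\end{notation}

\begin{remark}\label{facts}
We use the following standard facts.
\begin{enumerate}
\item A definable subcategory is generated by its points, so definable subcategories correspond to closed sets. They are closed under products, coproducts, summands, ultraproducts and pure-injective hulls. In particular, a set of pp formulas and negated pp formulas which is finitely satisfiable in $\D$ is satisfied in a pure-injective object of $\D$. We refer to this as \emph{compactness}.
\item If $N$ is pure-injective, then every finitely solvable system of pp conditions over $N$ is solvable. If moreover $m'\in N$ satisfies the pp-type of $m\in M$, then some morphism $M\to N$ sends $m$ to $m'$. An object $N$ is pure-injective if and only if each summation map $N^{(I)}\to N$ extends to $N^I$. Linearly compact objects are pure-injective.
\item An element with pp-type $q$ in a pure-injective lies in a minimal summand, its \emph{hull}, which depends only on $q$. The hull of a non-zero element is indecomposable if for all $\psi_1,\psi_2\notin q$ there is $\varphi\in q$ with $(\varphi\wedge\psi_1)+(\varphi\wedge\psi_2)\notin q$. This is Ziegler's criterion.
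\item Objects $M$ and $M'$ are elementarily equivalent if and only if, for every pair $F$, the groups $F(M)$ and $F(M')$ have the same finite order or are both infinite. Every object is elementarily equivalent to a coproduct of points.
\item An object $G$ of $\fun(\D)$ lies in the Serre subcategory generated by $F$ if and only if $(G)\subseteq(F)$ in $\Zg(\D)$. A simple object of $\fun(\D)$ is non-zero on exactly one point. If $M$ generates $\D$, then evaluation at $M$ is exact and faithful on $\fun(\D)$.
\end{enumerate}
\end{remark}

Throughout, $\pi$ denotes an irreducible element of $A=k[T,T^{-1}]$, and $V[f]$ is the kernel of $f\in A$ on an $A$-module $V$. The points of $\Zg(A)$ are the modules $A/(\pi^r)$, the $\pi$-Pr\"ufer modules, the $\pi$-adic modules and $k(T)$. By \cite[\S5.2.1]{PSL}, a set of points is closed if and only if it satisfies two conditions. If it contains $A/(\pi^r)$ for infinitely many $r$, then it contains the $\pi$-Pr\"ufer and $\pi$-adic modules. Unless it is a finite set of modules of finite length, it contains $k(T)$. The next lemma is read off from this description.

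\begin{lemma}\label{zgA}
Let $\mathcal{V}$ be a definable subcategory of $A\text{-}\mathbf{Mod}$.
\begin{enumerate}
\item If $k(T)\notin\mathcal{V}$, then some $f\neq0$ annihilates all $V\in\mathcal{V}$.
\item If the $\pi$-Pr\"ufer module is not in $\mathcal{V}$, then there is $r\geq1$ with $\pi^{r-1}V[\pi^r]=0$ for all $V\in\mathcal{V}$.
\item If the $\pi$-adic module is not in $\mathcal{V}$, then there is $r\geq1$ with $\pi^{r-1}V=\pi^rV$ for all $V\in\mathcal{V}$.
\end{enumerate}
The only point $V$ with $\pi^{r-1}V[\pi^r]\not\subseteq\pi^rV$ is $A/(\pi^r)$. Every irreducible closed subset of $\Zg(A)$ is the closure of a point.
\end{lemma}

\section{Bunches of chains and words.}\label{secwords}

The following is a coordinate-free form of a matrix problem of Nazarova and Roiter \cite{NR}; see also \cite{Bon}.

\begin{definition}\label{bunch}
A \emph{bunch of chains} $\B$ has a countable set of \emph{vertices}. Each vertex $v$ has two opposite \emph{sides}, $(v,-)$ and $(v,+)$. Each side carries a non-empty finite chain of \emph{letters}, and these chains are disjoint. Finally there is an involution $\ell\mapsto\bl$ on the set of all letters, whose fixed points are called \emph{terminal}. Write $v(\ell)$ for the vertex of $\ell$.

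For a linear relation $R$ put $RU=\{m\mid(m,m')\in R\text{ for some }m'\in U\}$. A \emph{representation} $M$ of $\B$ consists of vector spaces $M_v$, subspaces $\ell^-\subseteq\ell^+\subseteq M_{v(\ell)}$ for all letters $\ell$, and subspaces $R_\ell\subseteq M_{v(\ell)}\oplus M_{v(\bl)}$ for the non-terminal letters, such that:
\begin{enumerate}
\item if $\ell_1<\dots<\ell_r$ is the chain on a side of $v$, then $\ell_1^-=0$, $\ell_i^+=\ell_{i+1}^-$ and $\ell_r^+=M_v$;
\item if $\ell$ is non-terminal, then $R_{\bl}=R_\ell^{-1}$, $\ell^-=R_\ell0$ and $\ell^+=R_\ell M_{v(\bl)}$.
\end{enumerate}
Morphisms are families of linear maps which preserve these subspaces.
\end{definition}

Thus each $M_v$ has two finite filtrations, and $R_\ell$ amounts to an isomorphism $\ell^+/\ell^-\simeq\bl^+/\bl^-$. By giving each subspace its own sort, we regard the category $\Rep(\B)$ as a definable subcategory of a module category.

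\begin{definition}
A \emph{ray} on a side is a sequence of letters $D=\ell_1\ell_2\dots$, where $\ell_1$ lies on that side and $\ell_{i+1}$ lies on the side opposite to that of $\bl_i$. It stops at its first terminal letter, and is infinite if there is none. For $n\geq1$ let $D_n$ consist of the first $n$ letters of $D$, or of all of them if there are fewer. The rays on a side, and their truncations, are ordered lexicographically.

A \emph{word} at $v$ is a pair $w=(B,D)$ of rays on $(v,-)$ and $(v,+)$. Let $\Omega_v$ be the set of these, and $\Omega=\bigsqcup_v\Omega_v$. The \emph{cylinders}
\[
[w]_n=\{(B',D')\in\Omega_v\mid B'_n=B_n,\ D'_n=D_n\}
\]
form a basis for a topology in which each $\Omega_v$ is compact. For $u,w\in\Omega_v$ write $u\leq w$ (respectively $u\ll w$) if each ray of $u$ is at most (respectively strictly less than) the corresponding ray of $w$. Write $u<w$ if $u\leq w$ and $u\neq w$.
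\end{definition}

\begin{definition}
Suppose that the rays of $w$ are $E$ and $\ell E'$, in some order, with $\ell$ non-terminal. The \emph{neighbour of $w$ along $\ell$} is the word with rays $\bl E$ and $E'$. Its neighbour along $\bl$ is $w$, and passing to the neighbour along $\ell$ is a homeomorphism between open subsets of $\Omega$.

In this way $\Omega$ is a graph, in which a word has at most one edge on each side. Its components are called \emph{orbits}. An orbit is either a finite or infinite path, and then its words are \emph{aperiodic}, or a finite \emph{cycle}, and then its words are \emph{periodic}. A \emph{subshift} is a closed union of orbits.

Walk from $w_0=w$ in both directions without backtracking, taking the side $+$ of $w$ as the forward direction. This gives the \emph{line} $(w_i)_{i\in I}$ of $w$, where $I\subseteq\Z$ is an interval. We write $\ell_i$ for the letter leading from $w_{i-1}$ to $w_i$, and $v_i$ for the vertex of $w_i$. If $w$ is aperiodic then the $w_i$ are distinct. If $w$ lies on a cycle of length $p$ then $I=\Z$, and $w_i$ and $\ell_i$ depend only on $i$ modulo $p$.
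\end{definition}

We now recall the functorial filtrations, in the form which we need.

\begin{definition}
If $D_n=\ell_1\dots\ell_r$, put $D_n^\pm(M)=R_{\ell_1}\cdots R_{\ell_{r-1}}\ell_r^\pm$. By induction on $n$, as $D$ runs through the rays on a side of $v$, the intervals $D_n^-\subseteq D_n^+$ are the consecutive steps of a finite filtration of $M_v$, in lexicographic order. These filtrations become finer as $n$ grows. Put $D^+=\bigcap_nD_n^+$ and $D^-=\bigcup_nD_n^-$. For $w=(B,D)$ define pp formulas and a pair by
\[
P_{w,n}=B_n^+\cap D_n^+,\qquad Q_{w,n}=B_n^-+D_n^-,\qquad F_{w,n}=P_{w,n}/Q_{w,n}.
\]
These depend only on $[w]_n$. Put $P_w=B^+\cap D^+$ and $Q_w=B^-+D^-$. Following \cite{PP16}, an element of $P_w(M)\setminus Q_w(M)$ is called \emph{$w$-homogeneous}.

The \emph{support} $\Supp\mathcal{M}$ of a class $\mathcal{M}$ of representations is the set of words $w$ such that no $F_{w,n}$ vanishes on all of $\mathcal{M}$.
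\end{definition}

The support is closed, and depends only on the definable subcategory $\D$ generated by $\mathcal{M}$. By compactness, $w\in\Supp\D$ if and only if some pure-injective in $\D$ has a $w$-homogeneous element.

\begin{lemma}\label{grading}
Fix $M$, $v$ and $n$. There is a decomposition $M_v=\bigoplus_cM_c$, indexed by the cylinders $c=[w]_n$ in $\Omega_v$, with the following properties.
\begin{enumerate}
\item For $m\leq n$, the space $D_m^+(M)$, respectively $D_m^-(M)$, is the sum of those $M_c$ for which the rays $E$ of $c$ on the side of $D$ satisfy $E_m\leq D_m$, respectively $E_m<D_m$.
\item We have $M_{[w]_n}\simeq F_{w,n}(M)$, and $M_c\neq0$ if and only if $c$ meets $\Supp M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Two finite filtrations of a vector space have a common splitting. This gives (i) and the isomorphism in (ii). Applying (i) with $n+1$ in place of $n$, we see that $F_{w,n}(M)\neq0$ if and only if $F_{u,n+1}(M)\neq0$ for some $u\in[w]_n$. The last assertion follows, since a nested sequence of cylinders has a common point.
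\end{proof}

\begin{definition}
For a word $w$, let $\bS(w)_v=\prod_{v_i=v}kz_i$. Let $\ell^+$, respectively $\ell^-$, consist of the vectors supported on those $i$ for which the ray of $w_i$ on the side of $\ell$ begins with a letter $\leq\ell$, respectively $<\ell$. Let $R_\ell$ consist of the $(x,y)\in\ell^+\oplus\bl^+$ such that $x_i=y_j$ whenever the step from $i$ to $j=i\pm1$ is along $\ell$. This defines a linearly compact representation $\bS(w)$. The finitely supported vectors form a representation $S(w)$.
\end{definition}

By induction on $n$, in both representations $D_n^+$, respectively $D_n^-$, consists of the vectors supported on those $i$ for which the relevant ray $E$ of $w_i$ has $E_n\leq D_n$, respectively $E_n<D_n$. So in both,
\begin{equation}\label{values}
P_u=\{x\mid x_i=0\text{ unless }w_i\leq u\},
\end{equation}
the element $z_i$ is $w_i$-homogeneous, and the support is the closure of the orbit of $w$. Also $(P_u\cap Q_u)(S(w))$ is spanned by the $z_i$ with $w_i<u$.

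\begin{definition}
A \emph{sequence} along $w$ in $M$ is a family $m_i\in M_{v_i}$ $(i\in I)$ such that $(m_{i-1},m_i)\in R_{\ell_i}$, and such that $m_i\in\ell^+$ whenever a ray of $w_i$ is a single terminal letter $\ell$.

A \emph{cosequence} is a family of linear forms $\xi_i$ on $M_{v_i}$ such that $\xi_{i-1}(m)=\xi_i(m')$ for all $(m,m')\in R_{\ell_i}$, and such that $\xi_i(\ell^-)=0$ whenever a ray of $w_i$ is a single terminal letter $\ell$.

Using only the indices $i\geq0$ and the ray on the side $+$, we obtain \emph{half-sequences} and \emph{half-cosequences}.
\end{definition}

Since $\ell^+\subseteq\ell'^-$ whenever $\ell<\ell'$, sequences are the same as morphisms $S(w)\to M$, via $z_i\mapsto m_i$. Likewise cosequences are the same as morphisms $M\to\bS(w)$, via $m\mapsto\sum\xi_i(m)z_i$.

\begin{lemma}\label{seqs}
Let $w=(B,D)$ be a word and $M$ a representation.
\begin{enumerate}
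\item Let $(m_i)$ be a sequence and $(\xi_i)$ a cosequence. Then $m_i\in P_{w_i}(M)$, the form $\xi_i$ vanishes on $Q_{w_i}(M)$, and $\xi_i(m_i)$ is independent of $i$. If $v_i=v_j$, then $\xi_i(m_j)=0$ unless $w_i\leq w_j$.
\item If $M$ is pure-injective, then each element of $D^+(M)$ begins a half-sequence, and each element of $P_w(M)$ is the term $m_0$ of a sequence.
\item A form $\xi_0$ which vanishes on $Q_w(M)$ extends to a cosequence. If $D$ is infinite, a form $\xi_0$ which vanishes on $D_n^+(M)$ extends to a half-cosequence with $\xi_i=0$ for $i\geq n$.
\item Every support is a subshift.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The first assertions follow from the definitions. If $w_i\not\leq w_j$, then some ray of $w_j$ is less than that of $w_i$, so $P_{w_j}\subseteq Q_{w_i}$.

(ii) The required system of pp conditions is finitely solvable.

(iii) Suppose that a form $\xi$ vanishes on $R_\ell U$ for a subspace $U$. The rule $\xi'(m'+u)=\xi(m)$, for $(m,m')\in R_\ell$ and $u\in U$, is well defined. Any linear extension $\xi'$ vanishes on $U$ and is compatible with $\xi$. Repeat this step along $B$ and along $D$.

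(iv) Given a $w$-homogeneous element in a pure-injective, (ii) and (iii) provide a sequence and a cosequence with $\xi_0(m_0)=1$. By (i) each $m_i$ is $w_i$-homogeneous.
\end{proof}

For $u,w\in\Omega_v$ let $K(u,w)$ be the largest interval containing $0$ along which the lines of $u$ and $w$ have the same letters. The morphisms in the next lemma are the graph maps of \cite{Cra89}.

\begin{lemma}\label{graph}
If $u\leq w$, then keeping the coordinates in $K(u,w)$ and setting the others to zero defines a morphism $\bS(w)\to\bS(u)$. It takes $S(w)$ into $S(u)$.
\end{lemma}
\begin{proof}
Let $b$ be an end of $K(u,w)$, and let $\ell$ and $\ell'$ be the outward letters of $w_b$ and $u_b$. Either $\ell'<\ell$, and then the $b$th coordinate vanishes on $\ell'^+(\bS(w))$, or $\ell'=\ell$ is terminal. Hence the coordinate forms in $K(u,w)$, extended by zero, are a cosequence along $u$.
\end{proof}

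\begin{remark}\label{free}
Let $\B^\circ$ be obtained from $\B$ by inserting a new terminal letter at both ends of each chain and between any two consecutive letters. To give a representation of $\B^\circ$ is to give the relations $R_\ell$, and the subspaces $\ell^-\subseteq\ell^+$ for the old terminal letters, subject only to $R_{\bl}=R_\ell^{-1}$ and to $\ell^+\subseteq\ell'^-$ for old letters $\ell<\ell'$. These are universal Horn conditions which force no equations between vectors. This has two consequences for $\B^\circ$.
\begin{enumerate}
\item Every pp formula $\varphi$ has a \emph{free realisation}: there are a representation $Y$ of finite total dimension and a tuple $y$ in $Y$ with $\varphi(M)=\{h(y)\mid h\colon Y\to M\}$ for all $M$. To obtain $Y$, take the span of the variables of $\varphi$ modulo its linear equations, with the smallest subspaces and relations which satisfy its other conditions and the Horn conditions. Conversely, every such $(Y,y)$ defines a pp formula.
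\item The quotient of a representation by any family of subspaces is a representation, when given the images of the above relations and subspaces.
\end{enumerate}
The words of $\B$ form a subshift for $\B^\circ$, and $\Rep(\B)$ consists of the representations of $\B^\circ$ supported on it. None of our constructions changes on passing to $\B^\circ$. So it is enough to classify definable subcategories for $\B^\circ$.
\end{remark}

\begin{assumption}
In \S\S\ref{secper}--\ref{seclim} we replace $\B$ by $\B^\circ$.
\end{assumption}

\section{Periodic words and band points.}\label{secper}

\begin{definition}
Let $w$ lie on a cycle $O$ of length $p$. The ring $A$ acts on $S(w)$ by $Tz_i=z_{i+p}$. For an $A$-module $V$ put
\[
S(w,V)=S(w)\otimes_AV=\bigoplus_{0\leq i<p}z_i\otimes V.
\]
The sequences along $w$ in $M$ form an $A$-module $\Seq(M)$, with $(Ts)_i=s_{i+p}$. Morphisms $S(w,V)\to M$ are the same as $A$-linear maps $V\to\Seq(M)$.

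Let $C(M)$ be the two-term complex
\[
\bigoplus_{i\in\Z}R_{\ell_i}(M)\longrightarrow\bigoplus_{i\in\Z}M_{v_i},\qquad R_{\ell_i}\ni(m,m')\mapsto m[i-1]-m'[i],
\]
in degrees $1$ and $0$, where $m[i]$ denotes $m$ in the $i$th summand. Let $T$ act by lowering indices by $p$, and put $\Cok(M)=H_0(C(M))$. A linear form on $\Cok(M)$ is the same as a cosequence.
\end{definition}

Define $C^+$, $C^-$ and $\overline{C}$ like $C$, allowing families whose support is bounded below, bounded above, or arbitrary. Then $H_1(\overline{C})=\Seq(M)$. The exact sequence $0\to C\to C^+\oplus C^-\to\overline{C}\to0$ yields an exact sequence of $A$-modules
\begin{equation}\label{MV}
H_1(C^+)\oplus H_1(C^-)\to\Seq(M)\xrightarrow{\partial}\Cok(M)\to H_0(C^+)\oplus H_0(C^-),
\end{equation}
where $\partial s=s_i[i]$ for any $i$. We define the $A$-module $F_w(M)=\im\partial$.

The complex $C^+$ consists of vector spaces over $k((T^{-1}))$, and $C^-$ of vector spaces over $k((T))$. For $0\neq f\in A$ let $f_+^{-1}$ and $f_-^{-1}$ be the inverses of $f$ in these two fields. For a finitely supported sequence $t$ put
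\[
t^f=f_+^{-1}t-f_-^{-1}t\in\Seq(M).
\]
Then $ft^f=0$, and $(t^f)_0$ is a linear combination of the terms $t_{ap}$ with $a\in\Z$. The construction is natural in $M$.

\begin{lemma}\label{mvlemma}
Let $M$ be any representation.
\begin{enumerate}
\item We have $\partial s=0$ if and only if $s_0\in Q_w(M)$.
\item The map $\partial\colon\Seq(M)\to F_w(M)$ has an $A$-linear section, and $F_w(M)$ is pure in $\Cok(M)$.
\item If $\partial s=0$ and $fs=0$ with $f\neq0$, then $s=t^f$ for a finitely supported sequence $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\partial s=0$ if and only if $\xi_0(s_0)=0$ for all cosequences $\xi$. Now apply Lemma \ref{seqs}(i,iii).

(ii) The outer terms of \eqref{MV} are vector spaces over $k(T)$. So $\ker\partial$ is divisible, hence injective over $A$. Also $\Cok(M)/\im\partial$ is torsion-free, hence flat.

(iii) Write $s=s^+-s^-$ with $s^\pm\in H_1(C^\pm)$. Then $t=fs^+=fs^-$ has finite support, and $s=t^f$.
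\end{proof}

The first half of (ii) is the splitting property proved in \cite[Lemma 4.6]{Cra18} when $F_w(M)$ is finite-dimensional, and in \cite[Corollary 1.3]{BC} for $\Sigma$-pure-injective relations.

The words $w_0,\dots,w_{p-1}$ are distinct, and the filtrations of $S(w,V)$ are described as for $S(w)$. Hence $\Supp S(w,V)=O$ when $V\neq0$. By Lemma \ref{mvlemma}(i), sending $\partial s$ to the $z_0$-component of $s_0$ is an isomorphism $F_w(S(w,V))\simeq V$.

An endomorphism of $S(w,V)$ preserves each $P_{w_i}$, so it is triangular for the partial order on the $w_i$. It preserves each $R_{\ell_i}$, so all its diagonal entries equal the induced endomorphism of $V$. Therefore $\mathrm{End}(S(w,V))\to\mathrm{End}_A(V)$ is onto, with nilpotent kernel. Since $S(w,-)$ preserves products and coproducts, it preserves pure-injectivity. So for $U\in\Zg(A)$ the representation $S(w,U)$ is a point. We call it a \emph{band point}.

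\begin{proposition}\label{summand}
Let $N$ be pure-injective, $V=F_w(N)$, and $\sigma$ a section of $\partial$. Then the morphism $\iota\colon S(w,V)\to N$ given by $z_i\otimes x\mapsto\sigma(x)_i$ is a split monomorphism, and $V$ is pure-injective.
\end{proposition}
\begin{proof}
The functor $\Seq$ preserves products, so $\Seq(N)$ is pure-injective by the summation criterion. Hence so is its summand $V$. By Lemma \ref{mvlemma}(ii) there is a retraction $\rho\colon\Cok(N)\to V$. The rule $m\mapsto\sum z_i\otimes\rho(m[i])$, where $0\leq i<p$ and $v_i$ is the vertex of $m$, defines a morphism $\eta\colon N\to S(w,V)$. The endomorphism $\eta\iota$ induces $\rho\partial\sigma=1$ on $V$, so it is invertible.
\end{proof}

\begin{corollary}\label{findim}
A representation $Y$ of finite total dimension is a direct sum of representations $S(w)$ with $w$ on a finite path, and $S(w,A/(f))$ with $w$ periodic and $f\neq0$.
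\end{corollary}
\begin{proof}
This is classical, and we include the short argument. Let $Y\neq0$. By Lemma \ref{grading} its support is finite and non-empty, and $Y$ has a $w$-homogeneous element for each $w\in\Supp Y$. If $w$ is periodic, Proposition \ref{summand} splits off a non-zero summand. Otherwise $w$ lies on a finite path. Lemma \ref{seqs} then gives morphisms $S(w)\to Y\to\bS(w)=S(w)$ whose composite is unitriangular. Now use induction on the dimension.
\end{proof}

\section{Aperiodic words and string points.}\label{secaper}

For finite-dimensional string algebras, the points constructed here are those of Prest and Puninski \cite{PP04} and Harland \cite{Har}; see also \cite[\S3]{PP16}. We give a direct construction, because we need it for all bunches of chains and because we need Lemma \ref{truncate}.

\begin{assumption}
In \S\ref{secaper} let $w$ be aperiodic. Put $S=S(w)$, $\bS=\bS(w)$ and $J=\{i\mid w_i\leq w\}$. Let $q_w$ be the pp-type of $z_0$ in $\bS$.
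\end{assumption}

The line of $w_i$ is the line of $w$, reindexed. So whenever $w_j\leq w_i$, Lemma \ref{graph} gives an endomorphism of $\bS$ which preserves $S$ and sends $z_i$ to $z_j$. It moves the coordinates in some interval by a translation or reflection of $\Z$, and kills the others.

\begin{lemma}\label{eliminate}
The pp-type of any $w$-homogeneous element is contained in $q_w$.
\end{lemma}
\begin{proof}
Suppose that a $w$-homogeneous element satisfies $\psi$. Put $U=\psi(\bS)\cap P_w(\bS)$. By \eqref{values} and linear compactness, $U$ is a closed subspace of $k^J$. It is stable under all endomorphisms of $\bS$. By Lemma \ref{seqs}(iii) it contains a vector $y$ with $y_0=1$.

Suppose that $z_0\notin U$. Then there is a finitely supported form $\lambda(x)=\sum_{i\in J}b_ix_i$ which vanishes on $U$ and has $b_0\neq0$. Choose one whose support is as small as possible. Since $\lambda(y)=0$, we have $b_j\neq0$ for some $j\neq0$. Let $g$ be the graph map with $gz_0=z_j$, and let $\tau$ be the underlying partial injection of indices.

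The restriction of $\lambda g$ to $k^J$ vanishes on $U$, and its coefficient at $0$ is $b_j\neq0$. The map $\tau$ embeds its support in that of $\lambda$. We claim that $0$ is not in the image. Indeed, if $i\in J$ and $gz_i=z_0$, then $w\leq w_i$ by \eqref{values}. So $w_i=w$ and $i=0$, whereas $gz_0=z_j$. Hence the restriction of $\lambda g$ has smaller support than $\lambda$, a contradiction.
\end{proof}

The embedding $S\to\bS$ need not be pure. The next lemma is a substitute for purity.

\begin{lemma}\label{truncate}
If $\psi\in q_w$, then $\psi(S)$ meets the coset $\Gamma=z_0+(P_w\cap Q_w)(S)$.
\end{lemma}
\begin{proof}
Note that $\Gamma$ consists of the finitely supported $x\in k^J$ with $x_0=1$. Let $(Y,y)$ be a free realisation of $\psi$. There is a morphism $h\colon Y\to\bS$ with $h(y)\in\Gamma$; let $(\xi_i)$ be its cosequence. Suppose that $I$ is unbounded above. We will alter $h$, keeping $h(y)\in\Gamma$, so that $\xi_i=0$ for all large $i$.

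Put $Y'=Y/ky$, as in Remark \ref{free}(ii). For large $i$ the form $\xi_i$ factors through $Y'$. Hence, for large $i$, it vanishes on $E(i)^-(Y')$, where $E(i)$ is the forward ray of $w_i$. There are two cases.

Suppose first that $E(i)^-(Y')=E(i)^+(Y')$ for some large $i$. As $Y'$ is finite-dimensional, this space equals $E(i)_n^+(Y')$ for some $n$. By Lemma \ref{seqs}(iii) we may replace $\xi_{i+1},\xi_{i+2},\dots$ by forms on $Y'$ which are eventually zero. This does not change $h(y)$.

Otherwise $E(i)^-(Y')\neq E(i)^+(Y')$ for all large $i$. Only finitely many rays have this property, since $Y'$ is finite-dimensional. So $E(i)=E(i')$ for some $i\neq i'$. The words $w_i$ and $w_{i'}$ share a ray, so they are comparable. The resulting graph map $g$ translates all sufficiently large indices by some integer $e\neq0$. Since $gz_0$ is $0$ or $z_e$, the map $g$ takes $P_w(S)$ into $(P_w\cap Q_w)(S)$. Therefore $f(g)h(y)\in\Gamma$ for any polynomial $f$ with coefficients $f_a$ and $f_0=1$.

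For large $j$, the $j$th form of $f(g)h$ is $\sum_af_a\xi_{j-ae}$. Put $d=\dim Y$. The forms $\xi_j,\xi_{j-e},\dots,\xi_{j-de}$ are linearly dependent. Dividing a relation by its first non-zero coefficient, we find $f$ with $f_0=1$ such that the cosequence of $f(g)h$ has a zero term at some positive index. Replace all later terms by zero. The result is a cosequence, and it sends $y$ into $\Gamma$.

If $I$ is unbounded below, apply the same procedure in the other direction. In either case it preserves the vanishing of $\xi_i$ for large $i$. Now only finitely many $\xi_i$ are non-zero. So $h$ is a morphism $Y\to S$, and $h(y)\in\psi(S)\cap\Gamma$.
\end{proof}

\begin{definition}
The \emph{string point} $N(w)$ is the hull of $z_0$ in $\bS(w)$.
\end{definition}

\begin{proposition}\label{stringpoint}
The representation $N(w)$ is indecomposable and depends only on the orbit of $w$. Its support is the closure of that orbit. A definable subcategory $\D$ contains $N(w)$ if and only if $w\in\Supp\D$.
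\end{proposition}
\begin{proof}
Let $\psi_1,\psi_2\notin q_w$. By Lemma \ref{eliminate}, an element satisfying $q_w$ and $\psi_i$ lies in $Q_w$. By compactness there are $\varphi\in q_w$ and $n$ such that both formulas $\varphi\wedge\psi_i$ imply $Q_{w,n}$. Their sum is then not in $q_w$, so $N(w)$ is indecomposable by Ziegler's criterion.

Let $e\colon\bS\to N(w)$ be a projection. By Lemma \ref{seqs}(i), applied to the sequence $(ez_i)$ and the coordinate forms, $ez_i$ is $w_i$-homogeneous. It satisfies $q_{w_i}$, so this is its pp-type by Lemma \ref{eliminate}. Thus $N(w_i)\simeq N(w)$. The support of $N(w)$ is a subshift which contains $w$ and lies in $\Supp\bS$, so it is the closure of the orbit.

It remains to show that $N(w)\in\D$ if $w\in\Supp\D$. Take a $w$-homogeneous element $m$ in a pure-injective $N\in\D$, and a morphism $S\to N$ with $z_0\mapsto m$. By Lemma \ref{truncate}, each $\psi\in q_w$ is satisfied by an element of $m+Q_w(N)$. So $q_w$, together with the negations of all the $Q_{w,n}$, is finitely satisfiable in $\D$. A realisation in a pure-injective of $\D$ is $w$-homogeneous, and so has pp-type exactly $q_w$. Its hull is $N(w)$.
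\end{proof}

If each vertex occurs only finitely often on the line of $w$, then $N(w)=S(w)$. This follows by comparing dimensions, using Lemma \ref{grading}(ii).

\section{Lifting properties.}\label{seclift}

\begin{assumption}
In \S\ref{seclift} let $\D$ be a definable subcategory of $\Rep(\B)$. Let $\D'\subseteq\D$ be the definable subcategory generated by the string and band points in $\D$.
\end{assumption}

For periodic $w$, the class $\D_w=\{V\mid S(w,V)\in\D\}$ is a definable subcategory of $A\text{-}\mathbf{Mod}$. It has the same points as $\D'_w$, so the two are equal. By Proposition \ref{summand},
\begin{equation}\label{bandsin}
S(w,F_w(N))\in\D'\quad\text{for every pure-injective }N\in\D.
\end{equation}

By a \emph{box} we mean a pp formula $\beta\cap\delta$, where $\beta=B_n^\pm$ and $\delta=D_{n'}^\pm$ for rays $B$ and $D$ on the two sides of a vertex, with any choice of signs. Each $B_n^-$ is zero or has the form $E_n^+$ with $E_n<B_n$. If $E$ is the largest ray with a given truncation $E_n$, then $E_m^+=E_n^+$ for all $m\geq n$. So a non-zero box equals $P_{u,m}$ for some word $u$ and all large $m$.

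\begin{lemma}\label{box}
If a box implies a pp formula $\psi$ on $\D'$, then it implies $\psi$ on $\D$.
\end{lemma}
\begin{proof}
Write the box as $P_u$, with $u$ as above. Let $\Delta$ be the set of words $w\leq u$ such that no $P_{w,n}$ implies $\psi$ on $\D$. It is closed. If the lemma fails then $u\in\Delta$. As $\Delta$ is compact, we may minimise first one ray and then the other, and obtain a minimal element $w=(B,D)$ of $\Delta$.

We claim that
\begin{equation}\label{lower}
(P_w\cap Q_w)(M)\subseteq\psi(M)\quad\text{for all }M\in\D.
\end{equation}
By the modular law $P_w\cap Q_w=(B^-\cap D^+)+(B^+\cap D^-)$. Each $B_n^-$ is zero or equals $E^+$ for a ray $E<B$. In the latter case $B_n^-\cap D^+=P_{(E,D)}$, and $(E,D)\notin\Delta$ by minimality. This and the symmetric argument prove \eqref{lower}.

Since $w\in\Delta$, compactness gives a pure-injective $N\in\D$ and an element $m\in P_w(N)\setminus\psi(N)$. By \eqref{lower}, $m$ is $w$-homogeneous. Choose a sequence $s$ along $w$ with $s_0=m$. Again by \eqref{lower}, we reach a contradiction if $\psi(N)$ meets $m+(P_w\cap Q_w)(N)$.

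Suppose that $w$ is aperiodic. Then $N(w)\in\D'$ by Proposition \ref{stringpoint}. The element $z_0\in N(w)$ lies in $P_w\subseteq P_u$, so $\psi\in q_w$. Now apply Lemma \ref{truncate} and the morphism $S(w)\to N$ given by $s$.

Suppose that $w$ is periodic. The element $z_0\otimes\partial s$ of $S(w,F_w(N))$ lies in $P_w\subseteq P_u$, so it satisfies $\psi$ by \eqref{bandsin}. Hence so does its image $(\sigma\partial s)_0$ under $\iota$. By Lemma \ref{mvlemma}(i) this image lies in $m+(P_w\cap Q_w)(N)$.
\end{proof}

\begin{theorem}\label{density}
Every definable subcategory of $\Rep(\B)$ is generated by the string and band points which it contains.
\end{theorem}
\begin{proof}
Let $N\in\D$ be pure-injective. We construct $\kappa\colon E\to N$ with $E\in\D'$, such that every morphism from a finite-dimensional representation to $N$ lifts along $\kappa$. Free realisations then give $\kappa(\varphi(E))=\varphi(N)$ for every pp formula $\varphi$. So each pair which vanishes on $E$ vanishes on $N$. Thus $N\in\D'$, and $\D=\D'$.

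Let $\chi$ be a box. For each pp formula not implied by $\chi$ on $\D'$, choose a counterexample in $\D'$. Their product is an element $e\in\chi(E_\chi)$, with $E_\chi\in\D'$, which satisfies only the formulas implied by $\chi$ on $\D'$. By Lemma \ref{box} and Remark \ref{facts}(ii), each $m\in\chi(N)$ is the image of $e$ under a morphism $E_\chi\to N$. Let $\kappa\colon E\to N$ be the sum of these morphisms, for all $\chi$ and $m$, and of the morphisms $\iota\colon S(w,F_w(N))\to N$, for all periodic $w$. Then $E\in\D'$ by \eqref{bandsin}, and $\kappa(\chi(E))=\chi(N)$ for every box $\chi$.

\emph{Strings.} Let $\ell_1,\dots,\ell_r$ be consecutive letters of a line, where $r\geq0$. Let $\beta$ and $\delta$ be subspaces of the form $\ell^\pm$, on the two outward sides of this segment. We claim that every tuple in $N$ with
\[
m_0\in\beta,\qquad(m_{i-1},m_i)\in R_{\ell_i}\quad(1\leq i\leq r),\qquad m_r\in\delta
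\]
lifts to a tuple in $E$ with the same properties. The element $m_0$ lies in the box $\beta\cap R_{\ell_1}\cdots R_{\ell_r}\delta$, so it lifts to the first term of such a tuple in $E$. Subtracting the image of that tuple, we may assume that $m_0=0$. If $r=0$ we are done. Otherwise $m_1\in\bl_1^-$. By induction $(m_1,\dots,m_r)$ lifts, with $\bl_1^-$ in place of $\beta$, and we put $0$ in front of the lift. This proves the claim.

The claim shows that morphisms $S(w)\to N$ lift when $w$ lies on a finite path. With $\beta=\delta=0$, it also shows that a finitely supported sequence along a periodic word lifts to a finitely supported sequence.

\emph{Bands.} A morphism $S(w,A/(f))\to N$ is a sequence $s$ with $fs=0$. The sequence $(z_i\otimes\partial s)_i$ in $E$ is annihilated by $f$ and lifts $\sigma\partial s$. So we may assume that $\partial s=0$. By Lemma \ref{mvlemma}(iii) we have $s=t^f$ with $t$ finitely supported. Lift $t$ to a finitely supported sequence $t'$ in $E$. Then $(t')^f$ is annihilated by $f$ and lifts $s$.

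By Corollary \ref{findim} these two cases suffice.
\end{proof}

\section{Limits of words.}\label{seclim}

Proposition \ref{stringpoint} tells us which string points lie in a definable subcategory. We now treat the band points.

\begin{assumption}
In \S\ref{seclim} let $w=(B,D)$ be the chosen word $w_O$ on a cycle $O$ of length $p$.
\end{assumption}

\begin{lemma}\label{monotone}
Let $u\neq w$ be a word at the same vertex, and put $K=K(u,w)$. Let $(m_i)$ be a sequence and $(\xi_i)$ a cosequence along $u$.
\begin{enumerate}
\item There is a sign $\varepsilon$ such that $\xi_0(m_{ap})=0$ whenever $\varepsilon a>0$ and $ap\in K$.
\item If $u\ll w$ or $u\gg w$, then $K$ is finite, and $\xi_{ap}(m_{bp})=0$ for distinct $ap,bp\in K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that the forward ray of $u$ is less than $D$. For $ap\in K$, the forward ray of $u_{ap}$ first differs from $D$ by having a smaller letter. If $a$ increases by one, this happens $p$ places sooner. So these rays strictly decrease as $a$ increases. If the forward ray of $u$ is greater than $D$, they strictly increase. The same holds for backward rays as $a$ decreases.

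Hence $u\not\leq u_{ap}$ for all $a$ of one sign, and in case (ii) the words $u_{ap}$ are pairwise incomparable. Apply Lemma \ref{seqs}(i).
\end{proof}

\begin{proposition}\label{necessary}
Let $\D$ be a definable subcategory with support $X\supseteq O$. Then $Z_O=\Zg(\D_w)$ is non-empty and satisfies conditions \emph{(a)}, \emph{(b)} and \emph{(c)} of Theorem \ref{mainA}.
\end{proposition}
\begin{proof}
By Proposition \ref{summand}, $F_w(N)\in\D_w$ for each pure-injective $N\in\D$. This module is non-zero if $N$ has a $w$-homogeneous element, so $Z_O\neq\emptyset$.

Let $u^1,u^2,\dots$ be words in $X\setminus\{w\}$ converging to $w$, and put $K_j=K(u^j,w)$. Each integer lies in almost all the $K_j$. Choose $N_j\in\D$ with a sequence $m^j$ and a cosequence $\xi^j$ along $u^j$, such that $\xi^j_0(m^j_0)=1$. Let $N\in\D$ be the pure-injective hull of a non-principal ultraproduct of the $N_j$, and put $V=F_w(N)\in\D_w$. The $m^j$ define a sequence $m$ along $w$ in $N$.

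For each $n$ we have $Q_{w,n}=Q_{u^j,n}$ for almost all $j$. So Lemma \ref{mvlemma}(i) gives the following test for $s\in\Seq(N)$:
\begin{equation}\label{test}
\text{if $s_0$ is represented by $(x_j)$ with $\xi_0^j(x_j)\neq0$ for almost all $j$, then $\partial s\neq0$.}
\end{equation}

(a) Passing to a subsequence at the outset, we may assume that the sign $\varepsilon$ in Lemma \ref{monotone}(i) is the same for all $j$. Up to a unit, any non-zero $f\in A$ has the form $1+\sum_{\varepsilon a>0}f_aT^a$. Then $\partial(fm)\neq0$ by \eqref{test}. So $V$ is not a torsion module, and $k(T)\in\D_w$ by Lemma \ref{zgA}(i).

(b) Suppose that $u^j\ll w$ for all $j$, and fix $\pi$ and $r$. By Lemma \ref{graph}, restricting $m^j$ to $K_j$ and extending by zero gives a finitely supported sequence $t_{(j)}$ along $w$. The sequences $(t_{(j)})^{\pi^r}$ define $s\in\Seq(N)$ with $\pi^rs=0$.

The sequence $T^a\pi^{r-1}s$ is represented by the sequences $T^a(t_{(j)})^\pi$. By Lemma \ref{monotone}(ii), the value of $\xi_0^j$ on the $0$th term of $T^a(t_{(j)})^\pi$ is the constant term of the series $T^a(\pi_+^{-1}-\pi_-^{-1})$. This is independent of $j$. It is non-zero for some $a$, because $1/\pi$ is not a Laurent polynomial. By \eqref{test} we get $\pi^{r-1}\partial s\neq0$. So $\pi^{r-1}V[\pi^r]\neq0$ for all $r$, and Lemma \ref{zgA}(ii) applies.

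(c) Suppose that $u^j\gg w$ for all $j$, and fix $\pi$ and $r$. By Lemma \ref{graph}, restricting $\xi^j$ to the finite set $K_j$ gives a morphism $N_j\to S(w)=S(w,A)$. By Lemma \ref{monotone}(ii), the image of $m_0^j$ has $z_0$-component $1\in A$.

Reduce modulo $\pi^r$ and take the ultraproduct. The target becomes $S(w,W)$, where $W$ is an ultrapower of $A/(\pi^r)$. This is pure-injective, so the morphism extends to $N$. The induced map $V\to W$ sends $\partial m$ to $1$, and so $\pi^{r-1}\partial m\notin\pi^rV$. As $r$ is arbitrary, Lemma \ref{zgA}(iii) applies.
\end{proof}

To show that no further band points are forced, we write down pairs which detect them.

\begin{definition}\label{basic}
For $f,g\in A$ with $f\neq0$, put
\[
\alpha_{f,g}(M)=\{(gs)_0\mid s\in\Seq(M),\ fs=0\},\qquad
\delta_{f,g}(M)=\{m\mid g\cdot m[0]\in f\Cok(M)\}.
\]
The first is a pp formula, freely realised in $S(w,A/(f))$. The second is a pp formula because $\Cok(M)/f\Cok(M)$ is the cokernel of $C(M)\otimes_AA/(f)$, which is a scalar matrix between finite sums of the spaces $R_{\ell_i}(M)$ and $M_{v_i}$.

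Let $n$ be so large that distinct rays of words in $O$ differ within $n$ letters. Then $P_{w,n}=P_w$ and $Q_{w,n}=Q_w$ on every $S(w,V)$. Consider the following pairs.
\[
\begin{array}{l|l|l}
\text{type}&\text{pair}&\text{vanishes on $S(w,V)$ if and only if}\\\hline
A/(\pi^r)&\alpha_{\pi^r,\pi^{r-1}}/\delta_{\pi^r,1}&\pi^{r-1}V[\pi^r]\subseteq\pi^rV\\
\pi\text{-Pr\"ufer}&\alpha_{\pi^r,\pi^{r-1}}/Q_{w,n}&\pi^{r-1}V[\pi^r]=0\\
\pi\text{-adic}&P_{w,n}/\delta_{\pi^r,\pi^{r-1}}&\pi^{r-1}V=\pi^rV\\
k(T)&P_{w,n}/(\alpha_{f,1}+Q_{w,n})&fV=0
\end{array}
\]
Here $V\in\Zg(A)$, and the last column follows from Lemma \ref{mvlemma}(i,ii). The \emph{basic pairs} are these pairs, for all cycles and all choices of $\pi$, $r$, $f$ and $n$, together with all the pairs $F_{u,n}$ for $u\in\Omega$ and $n\geq1$.
\end{definition}

\begin{proposition}\label{sufficient}
Let $(X,(Z_O))$ be a pair as in Theorem \ref{mainA}. Let $\mathcal{Z}$ consist of the $N(u)$ with $u\in X$ aperiodic and the $S(w_O,U)$ with $O\subseteq X$ and $U\in Z_O$. For each string or band point outside $\mathcal{Z}$, there is a basic pair which is non-zero on that point and vanishes on $\mathcal{Z}$.
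\end{proposition}
\begin{proof}
The support of $\mathcal{Z}$ is $X$. For a point given by a word $u\notin X$, use $F_{u,n}$ with $[u]_n\cap X=\emptyset$. It remains to consider $S(w,U)$ with $O\subseteq X$ and $U\notin Z_O$.

Take the pair of the type of $U$. It is non-zero on $S(w,U)$. By Lemma \ref{zgA}, with a suitable choice of $r$ or $f$ in the last three types, it vanishes on $S(w,V)$ for all $V\in Z_O$, whatever the choice of $n$. Let $N$ be any other member of $\mathcal{Z}$. It is indecomposable and its support is not $O$, so $F_w(N)=0$ by Proposition \ref{summand}. We show that the pair vanishes on $N$, for a choice of $n$ which depends only on $X$.

\emph{The case $U=A/(\pi^r)$.} If $m\in\alpha_{\pi^r,\pi^{r-1}}(N)$, then $m[0]\in F_w(N)=0$. So $m\in\delta_{\pi^r,1}(N)$.

\emph{The case $U=k(T)$.} By (a) we may choose $n$ with $[w]_n\cap X=\{w\}$. The support of $N$ is the closure of an orbit in $X$ other than $O$, so it misses $[w]_n$. Hence $P_{w,n}(N)\subseteq Q_{w,n}(N)$.

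\emph{The Pr\"ufer case.} By (b) we may choose $n$ such that no $u\in[w]_n\cap X$ has $u\ll w$. By Lemma \ref{grading}, we have $B_{n'}^-\cap D_{n'}^-\subseteq Q_{w,n}$ on $N$ for all $n'\geq n$. By Lemma \ref{mvlemma}(iii), an element of $\alpha_{\pi^r,\pi^{r-1}}(N)$ has the form $(t^\pi)_0$ with $t$ finitely supported. It is a linear combination of the terms $t_{ap}$, and these lie in $B_{n'}^-\cap D_{n'}^-$ for large $n'$. So it lies in $Q_{w,n}(N)$.

\emph{The adic case.} By (c) we may choose $n$ such that no $u\in[w]_n\cap X$ has $u\gg w$. By Lemma \ref{grading}, we have $P_{w,n}\subseteq B_{n'}^++D_{n'}^+$ on $N$ for all $n'\geq n$. Since $N$ is pure-injective, $P_{w,n}(N)\subseteq B^+(N)+D^+(N)$. By symmetry it is enough to show that $y_0[0]\in\pi\Cok(N)$ for each half-sequence $y=(y_i)_{i\geq0}$.

The ring $k[T]$ acts on half-sequences, and we may assume that $\pi\in k[T]$ and $\pi(0)\neq0$. We seek a half-sequence $x$ and a sequence $s$ with
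\[
y_i=(\pi x)_i+s_i\quad\text{for all }i\geq0.
\]
For any $a\geq1$ write $1=\pi g+T^ah$ in $k[T]$. Then $x=gy$ and $s_i=(hy)_{i+ap}$ satisfy all the conditions whose indices are at least $-ap$. So the system is finitely solvable, and hence solvable in $N$. Now $y_0[0]=\pi\cdot x_0[0]+\partial s$, and $\partial s\in F_w(N)=0$.
\end{proof}

\section{String algebras and gentle algebras.}\label{secalg}

\begin{construction}\label{stringalg}
Let $\Lambda=kQ/(\rho)$ be a string algebra, with $Q$ finite. As in \cite[\S2]{Cra18}, give a sign to each arrow and inverse arrow, so that two of them with the same head and sign are of the form $y$ and $x^{-1}$ with $xy\in\rho$. Let $\B$ have the vertices of $Q$. On the side $(v,\varepsilon)$ put the chain $y<*<x^{-1}$, where $*$ is terminal and $y$ and $x^{-1}$ have head $v$ and sign $\varepsilon$. Either of $y$ and $x^{-1}$ may be absent. Let $\bar y=y^{-1}$.

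In a representation of $\B$ we have $R_y=\{(ym,m)\}$ for a linear map $y$. The filtration on the side above is $0\subseteq\im y\subseteq\ker x\subseteq M_v$. So $\Rep(\B)$ is the category of representations of $Q$ satisfying these relations $xy=0$, and it has the same pp formulas.

A path $\gamma\in\rho$ of length $n$ either acts as zero on all these representations, or equals $D_n$ for a ray $D$. In the latter case $D_n^-(M)=0$ and $D_n^+(M)=\gamma M$. By Lemma \ref{grading}, $\Lambda\text{-}\mathbf{Mod}$ consists exactly of the representations supported on the subshift of words which avoid $\rho$ and $\rho^{-1}$. This subshift is the space $\Omega$ of \S\ref{intro}. The representations $S(w)$ and $S(w,V)$ are the usual string and band modules.
\end{construction}

For complexes we use the reduction to a matrix problem which goes back to Bekkert and Merklen \cite{BM}; see also \cite{BD}. We need it for unbounded complexes of arbitrary projectives, so we give the details.

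\begin{assumption}
In the rest of \S\ref{secalg} let $\Lambda$ be a finite-dimensional gentle algebra, and let $\T=\mathcal{K}(\Lambda\text{-}\mathbf{Proj})$.
\end{assumption}

The category $\T$ is compactly generated \cite{Jor}, and its products and coproducts are formed degreewise. Every object is isomorphic to a \emph{minimal} complex, meaning one whose differential has image in the radical.

Here the role of pairs is played by \emph{coherent functors}, the cokernels of maps $\T(C',-)\to\T(C,-)$ with $C$ and $C'$ compact. Serre subcategories of coherent functors, definable subcategories and Ziegler-closed sets correspond to one another \cite{Kra02}. The model theory of $M\in\T$ is that of the flat module $\T(-,M)$ over the category of compact objects \cite{GaP}. The pure-injective flat modules are exactly those which come from pure-injective objects, and the summation criterion holds in $\T$ \cite{Kra00}. In particular, compactness is available in $\T$.

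\begin{construction}\label{gentlealg}
Call the maximal non-trivial non-zero paths of $\Lambda$ \emph{threads}. Add trivial threads so that each vertex has exactly two occurrences on threads. Number the occurrences on a thread $1,\dots,r$, from tail to head. The non-trivial non-zero paths correspond to the pairs $(a,b)$ of occurrences on a common thread with $a>b$. The product $(a,b)(b',c)$ is $(a,c)$ if $b$ and $b'$ are the same occurrence, and is zero otherwise.

Let $\B$ have the vertices $(v,n)$, where $v$ is a vertex of the quiver and $n\in\Z$. The two sides of $(v,n)$ are the pairs $(a,n)$, where $a$ is an occurrence of $v$. The letters on $(a,n)$ are the triples $(a,b,n)$ with $b$ on the thread of $a$, listed in increasing order by
\[
b=a+1,\dots,r,\ a,\ 1,\dots,a-1.
\]
The letter $(a,a,n)$ is terminal. For $b<a$ the involution exchanges $(a,b,n)$ and $(b,a,n+1)$. The words of $\B$ are the marked and graded homotopy words of \cite{BM,Ben}, and the cycles are the graded homotopy bands.

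Write a minimal complex as $M^n=\bigoplus_v\Lambda e_v\otimes E_v^n$, and put $E_a=E_v$ when $a$ is an occurrence of $v$. The differential consists of a linear map $E_a^n\to E_b^{n+1}$ for each path $(a,b)$. For a thread $\Theta$ put $E_\Theta=\bigoplus_{a\in\Theta}E_a$, filtered by the subspaces $L_a=\bigoplus_{b\leq a}E_b$. By the rule for products, to give the differential of $M$ is to give a differential $d$ on each $E_\Theta$ with $dL_a\subseteq L_{a-1}$. To give a chain map is to give a filtered chain map for each thread, such that the induced maps on $E_a=L_a/L_{a-1}$ agree for the two occurrences of each vertex.

Define a representation $\Phi M$ by $(\Phi M)_{(v,n)}=E_v^n$. For $b<a$ let
\[
R_{(a,b,n)}=\{(x+L_{a-1},\,dx+L_{b-1})\mid x\in L_a^n,\ dx\in L_b\}.
\]
For $\ell=(a,a,n)$, let $\ell^-$ and $\ell^+$ be the images in $E_a^n$ of the boundaries and of the cycles of $E_\Theta$ which lie in $L_a^n$. The axioms in Definition \ref{bunch} follow directly. A null-homotopic map of minimal complexes induces zero on the $E_v$, so we have a functor $\Phi\colon\T\to\Rep(\B)$. It takes string and band complexes to the representations $S(w)$ and $S(w,V)$.
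\end{construction}

\begin{lemma}\label{epivalence}
The functor $\Phi$ is full and dense, and reflects isomorphisms. For every pp formula $\varphi$, the functor $\varphi\Phi$ is coherent.
\end{lemma}
\begin{proof}
A chain map of minimal complexes which is invertible modulo the radical is invertible. So $\Phi$ reflects isomorphisms.

Given a representation, choose bases of all the spaces $\ell^+/\ell^-$ which correspond under the $R_\ell$. Lifting them gives, for each side $(a,n)$, a basis of the space $E_a^n$ at its vertex. Let $d$ send each basis vector belonging to a letter $(a,b,n)$ with $b<a$ to its partner, and the other basis vectors to zero. This defines a minimal complex which $\Phi$ takes to the given representation. So $\Phi$ is dense.

Let $M$ and $M'$ be minimal, and let $f\colon\Phi M\to\Phi M'$ be a morphism. Fix a thread $\Theta$ and choose bases for $\Phi M$ as above. Lift each basis vector for $(a,b,n)$ with $b<a$ to some $x\in L_a^n$ with $dx\in L_b$. Lift each basis vector for $(a,a,n)$ to a cycle $c\in L_a^n$. The leading terms of the elements $x$, $dx$ and $c$ form a basis of each $E_a$. So these elements form a basis of $E_\Theta$ adapted to the filtration.

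Since $f$ preserves $R_{(a,b,n)}$, there is $x'\in L'_a$ with $dx'\in L'_b$, such that the classes of $x'$ and $dx'$ are the images under $f$ of those of $x$ and $dx$. Similarly we find a cycle $c'\in L'_a$ for each $c$. Then $x\mapsto x'$, $dx\mapsto dx'$, $c\mapsto c'$ is a filtered chain map inducing $f$. So $\Phi$ is full.

For a finite-dimensional right module $G$, the functor $M\mapsto H^n(G\otimes_\Lambda M)$ is homological and preserves products and coproducts. By Brown representability for the dual \cite[Theorem 8.6.1]{Nee}, it is $\T(C,-)$ for some $C$, and $C$ is compact. Let $G_a$ be the uniserial right module with basis the occurrences $b\leq a$ on $\Theta$, where the path $(b,c)$ sends $b$ to $c$. Then $L_a=G_a\otimes_\Lambda M$ for minimal $M$. Now $E_a^n=H^n(L_a/L_{a-1})$, and $R_{(a,b,n)}$ is the image of the natural map
\[
H^n(L_a/L_b)\to H^n(L_a/L_{a-1})\oplus H^{n+1}(L_b/L_{b-1}).
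\]
So these functors are coherent. The relations determine the subspaces $\ell^\pm$ by pp formulas, and coherent functors are closed under kernels and cokernels. The last assertion follows.
\end{proof}

The next argument is the usual one for full interpretation functors; compare \cite[\S18.2]{PSL}.

\begin{proposition}\label{transfer}
The functor $\Phi$ preserves coproducts. It induces a bijection between definable subcategories, and a homeomorphism $\Zg(\T)\to\Zg(\Rep(\B))$. Objects $M$ and $M'$ are elementarily equivalent if and only if $\Phi M$ and $\Phi M'$ are.
\end{proposition}
\begin{proof}
By Lemma \ref{epivalence}, $\Phi$ is a bijection on isomorphism classes, and preserves products, coproducts and pure monomorphisms. So it preserves and reflects indecomposability. It preserves pure-injectivity by the summation criterion. Conversely, suppose that $\Phi M$ is pure-injective, and let $i\colon M\to M'$ be a pure monomorphism into a pure-injective. Then $\Phi i$ has a retraction $\Phi r$, and $ri$ is invertible. So $M$ is pure-injective. Thus $\Phi$ is a bijection on points.

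The remaining assertions follow once we show that every coherent functor has a finite filtration with factors $F\Phi$, for pairs $F$. Write $\Phi_x$ for the functor $M\mapsto(\Phi M)_x$, where $x$ is a vertex of $\B$. Only the zero object is annihilated by all the $\Phi_x$, so they generate the category of coherent functors as a Serre subcategory. It is therefore enough to show that each coherent subfunctor $G\subseteq\Phi_x$ has the form $\varphi\Phi$.

There are a compact object $C$ and $c\in\Phi_x(C)$ with $G(M)=\{(\Phi h)(c)\mid h\colon C\to M\}$. Let $q$ be the pp-type of $c$ in $\Phi C$. Then $G\subseteq\varphi\Phi$ for all $\varphi\in q$. If $M$ is pure-injective, then $G(M)=\bigcap_{\varphi\in q}\varphi(\Phi M)$, by Remark \ref{facts}(ii) and the fullness of $\Phi$. By compactness $G=\varphi\Phi$ for some $\varphi\in q$.
\end{proof}

The string and band points of $\T$ are, by definition, the points corresponding to those of $\Rep(\B)$.

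\section{Proofs of the main theorems.}\label{secend}

By Construction \ref{stringalg} and Proposition \ref{transfer}, it is enough to work in $\Rep(\B)$.

\begin{proof}[Proof of Theorem \ref{mainA}]
Send a definable subcategory $\D$ to the pair with $X=\Supp\D$ and $Z_O=\Zg(\D_{w_O})$. This pair has the required properties by Lemma \ref{seqs}(iv) and Proposition \ref{necessary}. By Proposition \ref{stringpoint}, the string and band points in $\D$ are exactly those listed in the theorem. They generate $\D$ by Theorem \ref{density}. So the assignment is injective, and it preserves and reflects inclusions.

Given any pair as in the theorem, let $\D$ be generated by the set $\mathcal{Z}$ of Proposition \ref{sufficient}. Then $\Supp\D=X$, and by that proposition $\D$ contains no band point outside $\mathcal{Z}$. So $\D$ is sent to the given pair.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
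(i) Let $\mathcal{Y}$ be an irreducible closed set, with pair $(X,(Z_O))$. Suppose that two cylinders meet $X$. The corresponding open sets $(F_{u,n})$ and $(F_{u',n'})$ meet $\mathcal{Y}$, so their intersection meets $\mathcal{Y}$. By Theorem \ref{density} it contains a string or band point of $\mathcal{Y}$. Hence some orbit in $X$ meets both cylinders.

So for each cylinder meeting $X$, the union of the orbits in $X$ which meet it is open and dense in $X$. There are countably many cylinders, and $X$ is locally compact and Hausdorff. By Baire's theorem some word $w\in X$ has a dense orbit.

If this orbit is a cycle $O$, then $X=O$. By Theorem \ref{mainA} the closed subsets of $\mathcal{Y}$ correspond to those of $Z_O$. So $Z_O$ is the closure of a point $U$ by Lemma \ref{zgA}, and $\mathcal{Y}$ is the closure of $S(w_O,U)$.

Otherwise the closure of $N(w)$ has a pair $(X,(Z'_O))$ with $Z'_O\subseteq Z_O$. Suppose that $Z'_O\neq Z_O$ for some $O$. Consider the pair $(O,Z_O)$, and the pair obtained from that of $\mathcal{Y}$ by replacing this one set $Z_O$ with $Z'_O$. They define proper closed subsets of $\mathcal{Y}$. Their union contains all the string and band points of $\mathcal{Y}$, so it is $\mathcal{Y}$. This contradicts irreducibility, and so $\mathcal{Y}$ is the closure of $N(w)$.

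(ii) Let $N$ be a point. By (i), some string or band point $N'$ generates the same definable subcategory $\D$. Suppose that a pair has finite non-zero value on $N$ or on $N'$. It then has finite non-zero length in $\fun(\D)$, so $\fun(\D)$ has a simple object. That object is non-zero on both points, and $N\simeq N'$ by Remark \ref{facts}(v). Otherwise each pair is zero on both points or infinite on both, so they are elementarily equivalent.

(iii) This follows from (ii) and Remark \ref{facts}(iv), since pairs commute with coproducts.
\end{proof}

\begin{corollary}\label{invariants}
The open sets given by the basic pairs of Definition \ref{basic} form a basis of the Ziegler topology. Objects $M$ and $M'$ are elementarily equivalent if and only if, for every basic pair $F$, the groups $F(M)$ and $F(M')$ have the same finite order or are both infinite.
\end{corollary}
\begin{proof}
By Proposition \ref{sufficient} and Theorem \ref{density}, every closed set is the common zero set of some basic pairs. This is the first assertion.

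Suppose that $M$ and $M'$ agree on the basic pairs. Then they generate the same definable subcategory $\D$. A pair which is finite on either object has finite length in $\fun(\D)$. So it is enough to compare the values of a simple object $G$ of $\fun(\D)$. Choose a basic pair $F$ with $\emptyset\neq(F)\subseteq(G)$ in $\Zg(\D)$. By Remark \ref{facts}(v), $F$ has finite length $r\geq1$ and all its composition factors are $G$. Hence $|F(M)|=|G(M)|^r$, and likewise for $M'$. So $M$ and $M'$ agree on $G$. The converse is Remark \ref{facts}(iv).
\end{proof}

In many cases elementary equivalence in Theorem \ref{mainB}(ii) can be replaced by isomorphism.

\begin{corollary}\label{isolated}
A point $N$ whose support has an isolated word $w$ is isomorphic to a string or band point.
\end{corollary}
\begin{proof}
Choose $n$ with $[w]_n\cap\Supp N=\{w\}$. By Lemma \ref{grading}, on $N$ we have
\[
P_{w,n}\subseteq P_{w,n'}+Q_{w,n}\quad\text{and}\quad P_{w,n}\cap Q_{w,n'}\subseteq Q_{w,n}\qquad\text{for all }n'\geq n.
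\]
By the first inclusion and pure-injectivity, there is $m\in P_w(N)\setminus Q_{w,n}(N)$. By the second, every element of $P_w(N)$ in the coset $m+Q_{w,n}(N)$ is $w$-homogeneous. If $w$ is periodic, apply Proposition \ref{summand}.

If $w$ is aperiodic, then by Lemma \ref{truncate} and the second inclusion each $\psi\in q_w$ has a solution in this coset. So the coset contains an element satisfying all of $q_w$. Its pp-type is $q_w$ by Lemma \ref{eliminate}, and therefore $N\simeq N(w)$.
\end{proof}

For a domestic string algebra $\Omega$ is countable \cite{Rin95}, so every non-empty subshift has an isolated word. Corollary \ref{isolated} thus gives another proof of the classification in \cite{PP16}, over any field.

\begin{example}
The Kronecker algebra has one cycle. Mark a long string near its middle. A preprojective string gives a word $u\gg w_O$, a preinjective string gives a word $u\ll w_O$, and a regular string gives neither. So infinitely many preprojectives force all the adic band points into a closed set, and infinitely many preinjectives force all the Pr\"ufer band points. This agrees with \cite{Pre98,Rin98}.
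\end{example}

\begin{example}
Let $\Lambda=k[x,y]/(xy,x^2,y^3)$. The strings $a=xy^{-1}$ and $b=xy^{-1}y^{-1}$ can be concatenated freely, so each subshift of $\{a,b\}^{\Z}$ gives a subshift $X\subseteq\Omega$. Suppose that it has no periodic points. By Theorem \ref{mainA} there is exactly one definable subcategory with support $X$, and its definable subcategories correspond to the subshifts of $X$. In particular, each infinite minimal subshift of $\{a,b\}^{\Z}$ gives a minimal non-empty closed subset of the Ziegler spectrum.
\end{example}

\end{document}
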